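\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\theoremstyle{remark}
\newtheorem{rema}{Remark}[section]

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\title[Hecke algebras of complex crystallographic groups]{Hecke algebras of complex crystallographic groups and their centers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

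\begin{abstract}
A finite linear group $W$ acting on a complex torus $V/\Lambda$ determines a family of Hecke algebras $H_\tau$ deforming the group algebra of $\Lambda\rtimes W$. For Weyl groups these are the double affine Hecke algebras. We prove the conjecture of Etingof and Ma on the classical members of this family, the analogues of the case $q=1$, for every group and every value of the parameters. The algebra $H_\tau$ is a finite module over its center. The spectrum $M_\tau$ of the center is an irreducible affine variety of dimension $2\dim V$, and $H_\tau$ is generically Azumaya of degree $|W|$. A generic irreducible representation is the monodromy of a system of elliptic Dunkl equations. We also show that $M_\tau$ is always normal. Finally, we construct a basis of the center, which exhibits the varieties $M_\tau$ as a flat deformation of $(\CC^*)^{2\dim V}/W$.
\end{abstract}

\maketitle

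\section*{Introduction}

At $q=1$ a double affine Hecke algebra (DAHA) has a large center, and its representations are governed by an affine variety. In rank $1$, Oblomkov \cite{O1} showed that this variety is a cubic surface, which deforms $(\CC^*)^2/\ZZ_2$. Etingof \cite{E} placed DAHA in a much larger class. He attached a Hecke algebra $H_\tau$ to any finite group $W\subset GL(V)$ preserving a lattice $\Lambda$ of full rank in a complex vector space $V$. The main examples come from the crystallographic complex reflection groups. They include the generalized DAHA of \cite{EOR,EGO}, as well as algebras attached to the groups $G(\ell,p,n)$, $\ell=3,4,6$, and to a number of exceptional groups.

The analogue of the condition $q=1$ is a system of linear equations on $\tau$, whose solutions we call \emph{classical}. For classical $\tau$, Etingof and Ma \cite{EM} used elliptic Dunkl operators to construct $|W|$-dimensional representations $\pi_{\mathcal L,\nabla}$ of $H_\tau$, labelled by flat line bundles on $V/\Lambda$. Their paper ends with the conjecture that for all $W,V,\Lambda$ and all classical $\tau$:
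\begin{enumerate}
\item[(a)] $H_\tau$ is a finitely generated module over its center;
\item[(b)] the center is the ring of functions on an irreducible affine variety $M_\tau$ of dimension $2\dim V$;
\item[(c)] $H_\tau$ is Azumaya of degree $|W|$ at the generic point of $M_\tau$;
\item[(d)] the family $\pi_{\mathcal L,\nabla}$ gives the generic irreducible representations of $H_\tau$.
\end{enumerate}
We prove this conjecture in full (Theorems \ref{center} and \ref{reps}). We also prove that $M_\tau$ is normal and varies in a flat algebraic family. No classification of groups is used.

As recorded in \cite{EM}, the conjecture was known for Weyl groups \cite{Ch} and for $\dim V=1$ \cite{EOR}. For Weyl groups much more is known about the center: see \cite{O2}, where normality is among the results, and the work of Chalykh and Ryan \cite{CR} on type $C^\vee C_n$. These papers depend on the Lusztig--Demazure representation, and it is noted in \cite{CR} that no such representation is available even for the generalized DAHA of types $E_6,E_7,E_8$. For arbitrary $W$, Etingof \cite{E} proved flatness of $H_\tau$ when $\tau$ is a formal parameter. The formal algebras have recently been studied by means of Floer theory in \cite{HKTY}.

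Our plan comes from \cite{O1}. There the algebra is viewed as a deformation of $\CC[X^{\pm1},P^{\pm1}]\rtimes\ZZ_2$ and is embedded into an algebra whose center is evident. Central elements are then controlled by showing that their possible singularities lie in codimension $2$. We keep both steps. The embedding becomes an analytic one, and the codimension $2$ argument is used to produce central elements.

In Section 1 we recall the algebra $H_\tau$ and the representations $\pi_{\mathcal L,\nabla}$, and we compute the leading term of the monodromy along a straight segment when $\nabla$ goes to infinity. This is the simplest case of the WKB method, whose application to traces of monodromy is familiar from \cite{GMN}. It follows that $H_\tau$ embeds into an algebra of holomorphic matrix functions, for every classical $\tau$.

Section 2 contains the main step: the trace of such a matrix function is again an element of $H_\tau$. Razmyslov's identity \cite{R} writes the trace as a fraction in many ways. At $\tau=0$ the denominators have common zeros only in codimension $2$, so the trace belongs to the algebra to every order in $\tau$. The asymptotics of Section 1 bound the number of terms independently of the order, and analytic continuation then reaches all $\tau$.

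In Section 3 we deduce (a) and (b). We also show that the traces of translations form a basis of the center. The same argument gives normality.

In Section 4 we prove (c), and we prove (d) in a strong form: the points of the smooth Azumaya locus which do not come from Dunkl operators lie in a proper analytic subset. The argument is in the spirit of the properness theorem for the Riemann--Hilbert map in \cite{IIS}.

The Appendix proves an auxiliary statement, that straight segments span the algebra. It is a metric version of the reduction of words used by Etingof and Rains \cite{ER} for Coxeter groups. The use of geodesics as generators is also suggested by the Floer-theoretic point of view of \cite{HKTY}.

\section{Hecke algebras of complex tori}

Let $V$ be a complex vector space of dimension $r$, let $\Lambda\subset V$ be a lattice of rank $2r$, and let $W\subset GL(V)$ be a finite group preserving $\Lambda$. We put
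$$d=|W|,\qquad X=V/\Lambda,\qquad \Gamma=\Lambda\rtimes W,$$
and fix a $W$-invariant Hermitian norm on $V$. A \emph{mirror} is a complex affine hyperplane $F\subset V$ whose pointwise stabilizer $\Gamma_F\subset\Gamma$ is nontrivial. The group $\Gamma_F$ is cyclic of some order $n_F$, generated by the rotation $s_F$ through $2\pi/n_F$. The mirrors form a locally finite family. Let $V^\circ$ be their complement and $X^\circ=V^\circ/\Lambda$.

Choose a point $x\in V$ with trivial stabilizer in $\Gamma$. The braid group $\Br=\pi_1^{\rm orb}(X^\circ/W)$ consists of the homotopy classes of paths in $V^\circ$ which start at a point of $\Gamma x$ and end at $x$. If $p$ starts at $\gamma x$, then $pp'$ is the path $\gamma p'$ followed by $p$. This group is finitely generated, being an extension of $W$ by $\pi_1(X^\circ)$.

Let $p$ be a path from $x$ to a point $z$ close to a point of $F$ which lies on no other mirror. Follow $s_F^{-1}p$, then the arc of angle $2\pi/n_F$ from $s_F^{-1}z$ to $z$, and then $p$ backwards. The resulting element of $\Br$ is called a \emph{braid reflection} around $F$.

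\begin{defi}[\cite{E,EM}]
Let $\tau=(\tau_{F,m})$, $1\le m\le n_F$, be complex numbers depending only on $m$ and the $\Gamma$-orbit of $F$. The Hecke algebra $H_\tau$ is the quotient of $\CC[\Br]$ by the relations
$$\prod_{m=1}^{n_F}\bigl(T-e^{2\pi{\rm i}m/n_F}e^{\tau_{F,m}}\bigr)=0,$$
where $F$ is any mirror and $T$ is any braid reflection around $F$. The parameter $\tau$ is \emph{classical} if $\sum_m\tau_{F,m}=0$ for all $F$.
\end{defi}

From now on $\tau$ belongs to the vector space of classical parameters. We have $H_0=\CC[\Gamma]$. The relations take the form
\begin{equation}\label{hecke}
T^{n_F}=1+\sum_{0<j<n_F}b_{F,j}T^j,
\end{equation}
and every $\Gamma$-invariant collection $b=(b_{F,j})$ comes from some $\tau$.

\subsection{Segments}
For $z\in V^\circ$ the group $\Br$ acts on the right, freely and transitively, on the homotopy classes of paths in $V^\circ$ from $\Gamma x$ to $z$. Take the span of these classes and tensor it with $H_\tau$ over $\CC[\Br]$. We obtain a free right $H_\tau$-module $P(z)$ of rank $1$.

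Call $z$ \emph{visible} if all the segments $[a,z]$, $a\in\Gamma x$, lie in $V^\circ$. We choose $x$, and then a second point $y$, so that:
\begin{enumerate}
\item[(G1)] no point of $\Gamma x$ lies on a real affine hyperplane containing two distinct mirrors;
\item[(G2)] $y$ is visible, and the vectors $w(y-\gamma x)$, for $(w,\gamma)\in W\times\Gamma$, are pairwise distinct.
\end{enumerate}
Each condition holds outside countably many proper real affine subspaces. We write
$$\sigma_\gamma=[\gamma x,y]\in P(y),\qquad v_\gamma=y-\gamma x .$$
Note that $P(y)=\sigma_1H_\tau$.

\begin{prop}\label{span}
Let $z$ be visible. In $P(z)$, any polygonal path of length less than $L$ is a linear combination of the segments $[a,z]$ with $a\in\Gamma x$, $|a-z|<L$. In particular, the $\sigma_\gamma$ span $P(y)$. The same holds for the algebra defined by (\ref{hecke}) over any commutative ring containing the elements $b_{F,j}$.
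\end{prop}

The proof is given in the Appendix.

\subsection{The Dunkl representation}
We write the construction of \cite{EM} in a trivialization over $V$. Let $\overline V^*$ be the space of antilinear forms on $V$. A form $\beta\in\overline V^*$ defines a holomorphic line bundle on $X$ with constant multipliers $e^{\beta(\lambda)}$, $\lambda\in\Lambda$. Call $\beta$ \emph{regular} if the class of this bundle has trivial stabilizer in $W$. The other $\beta$ form a locally finite union of proper complex affine subspaces. Therefore
$$\Omega=\{(\eta,\beta)\in V^*\times\overline V^*\ :\ \beta\text{ is regular}\}$$
is a connected complex manifold, and its ring of holomorphic functions $\OO(\Omega)$ is a domain. A point of $\Omega$ determines the flat line bundle $(\mathcal L,\nabla)$ given by the character $e^{\eta+\beta}$ of $\Lambda$. Changing $\eta$ changes $\nabla$ but not $\mathcal L$.

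On the space $\CC^W$ with basis $e_w$, $w\in W$, define a representation $\rho_\beta$ of $\Gamma$ and diagonal operators $\Delta_\eta(v)$ by
$$\rho_\beta(g)e_w=e_{gw},\quad \rho_\beta(\lambda)e_w=e^{-\beta(w^{-1}\lambda)}e_w,\quad \Delta_\eta(v)e_w=\eta(w^{-1}v)e_w,$$
where $g\in W$, $\lambda\in\Lambda$, $v\in V$.

\begin{prop}[{\cite[Sections 3, 5, 6]{EM}}]\label{dunkl}
For regular $\beta$ there is a $d\times d$ matrix $A=A_{\tau,\beta}$ of holomorphic $1$-forms on $V^\circ$ with the following properties.
\begin{enumerate}
\item $A$ is linear in $\tau$ and holomorphic in $\beta$. It extends holomorphically to all $\beta$ after multiplication by an entire function of $\beta$ which has no regular zeros.
\item The entry of $A$ in position $(gw,w)$ is zero unless $g$ is a reflection. In that case it vanishes on the tangent vectors fixed by $g$.
\item Near any $z\in V$ we have $A=\sum_{F\ni z}A_F\,d\alpha_F/\alpha_F$ up to a holomorphic form. Here $\alpha_F$ is an affine equation of $F$, the matrix $A_F$ is holomorphic, and $A_F|_F=\rho_\beta(c_F)$ for an element $c_F\in\CC[\Gamma_F]$ depending only on $\tau$.
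\item For each $\eta\in V^*$ the system
\begin{equation}\label{system}
\partial_v\psi=\bigl(\Delta_\eta(v)+A(v)\bigr)\psi,\qquad v\in V,
\end{equation}
is flat and invariant under $\psi(z)\mapsto\rho_\beta(\gamma)\psi(\gamma^{-1}z)$, $\gamma\in\Gamma$. Its monodromy factors through $H_\tau$ and, up to isomorphism, depends only on $\tau$ and $(\mathcal L,\nabla)$.
\end{enumerate}
\end{prop}

This monodromy is the representation $\pi_{\mathcal L,\nabla}$. The entries of $A$ are linear combinations of the sections $f^{\mathcal L}_{H,j}$ of \cite[Section 3.1]{EM}. Each of them is pulled back from an elliptic curve, where it is the unique section of a nontrivial bundle of degree $0$ with one simple pole and prescribed residue. Up to an exponential factor it is therefore
$$\frac{\vartheta(\zeta+\kappa)\,\vartheta'(0)}{\vartheta(\zeta)\,\vartheta(\kappa)}\,d\zeta,$$
where $\vartheta$ is the odd theta function and $\kappa$ is linear in $\beta$. This gives the dependence on $\beta$ stated in (1).

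For a path $p$ in $V^\circ$, let $\Psi(p)$ be the transport matrix of (\ref{system}) along $p$. If $p$ starts at $\gamma x$, put
$$\pi(p)=\Psi(p)\rho_\beta(\gamma).$$
This matrix is holomorphic in $(\tau,\eta,\beta)$. For fixed $\tau$ we obtain a homomorphism $\pi:H_\tau\to\Mat_d(\OO(\Omega))$, and a linear map on $P(y)$ satisfying $\pi(\sigma_1h)=\pi(\sigma_1)\pi(h)$. The matrix $\pi(\sigma_1)$ is invertible.

\subsection{Asymptotics of the monodromy}
Let $V_0\subset V$ be the countable subgroup generated by $\Lambda$, $Wx$ and $Wy$. Call $\theta\in V^*$ \emph{generic} if $\re\theta$ is injective on $V_0$. Such forms are dense in $V^*$. Put
$$N_\theta(v)=\max_{w\in W}\re\theta(wv).$$
For generic $\theta$ and $v\in V_0$, let $v^\theta$ be the unique point of the orbit $Wv$ where this maximum is attained. Let $E_\theta(v)$ be the coordinate projection onto the span of those $e_w$ for which $w^{-1}v=v^\theta$.

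\begin{lem}\label{wkb}
Let $\theta$ be generic. Evaluate $\Psi$ at $(\tau,\eta+s\theta,\beta)$ and let $s\to+\infty$. The following hold locally uniformly in $(\tau,\eta,\beta)$.
\begin{enumerate}
\item If $p$ is a polygonal path in $V^\circ$ of length $L$, then $\Psi(p)=O(e^{s\|\theta\|L})$.
\item If $p=[a,a+v]\subset V^\circ$ and $v\in V_0$, then
$$e^{-s\theta(v^\theta)}\Psi(p)\longrightarrow e^{\eta(v^\theta)}E_\theta(v).$$
\end{enumerate}
\end{lem}

\begin{proof}
Consider a segment $a+uv$, $0\le u\le1$. Let $\nu$ be a diagonal entry of $\Delta_\theta(v)$ with the largest real part. Put $D=\Delta_\theta(v)-\nu$ and $B(u)=\Delta_\eta(v)+A(v)|_{a+uv}$. Variation of constants gives
$$e^{-s\nu}\Psi=\sum_{k\ge0}\ \int\limits_{0<u_1<\dots<u_k<1}e^{s(1-u_k)D}B(u_k)e^{s(u_k-u_{k-1})D}\cdots B(u_1)e^{su_1D}\,du .$$
All the exponentials have norm at most $1$, so the $k$-th term is bounded by $\sup\|B\|^k/k!$. Since $\re\nu\le\|\theta\||v|$, multiplying over the edges of a path proves (1).

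In case (2) we have $\nu=\theta(v^\theta)$, and $e^{suD}\to E=E_\theta(v)$ for each $u>0$. If both $e_w$ and $e_{gw}$ lie in the image of $E$, then $gv=v$. Hence $EA(v)E=0$ by Proposition \ref{dunkl}(2), and $EB(u)E=\eta(v^\theta)E$. Dominated convergence proves (2).
\end{proof}

By (G2), the real numbers $N_\theta(v_\gamma)$, $\gamma\in\Gamma$, are pairwise distinct, and each $E_\theta(v_\gamma)$ has rank $1$. Along the ray $(\tau,s\theta,\beta)$ we have
\begin{equation}\label{lead}
e^{-s\theta(v_\gamma^\theta)}\pi(\sigma_\gamma)\longrightarrow E_\theta(v_\gamma)\rho_\beta(\gamma).
\end{equation}
The limit is a nonzero multiple of a matrix unit, and it does not depend on $\tau$.

\begin{cor}\label{faithful}
For every $\tau$:
\begin{enumerate}
\item The functions $\pi(\sigma_\gamma)$ on $\Omega$ are linearly independent over $\CC$. The map $\pi:H_\tau\to\Mat_d(\OO(\Omega))$ is injective.
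\item Outside a proper analytic subset of $\Omega$, evaluation of $\pi$ maps $H_\tau$ onto $\Mat_d(\CC)$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) By (\ref{lead}), these functions have distinct exponential rates of growth along the ray. Injectivity now follows from Proposition \ref{span}.

(2) The set
\begin{equation}\label{cone}
C_\theta=\{v\in V:\ \re\theta(v)>\re\theta(wv)\text{ for all }w\ne1\}
\end{equation}
is an open cone. It contains $v_1^\theta$, so it is nonempty and meets every coset of $\Lambda$. Given $w,g\in W$, we can thus choose $\lambda\in\Lambda$ such that $w^{-1}v_\gamma\in C_\theta$ for $\gamma=\lambda g$. The limit (\ref{lead}) is then a multiple of the matrix unit in position $(w,g^{-1}w)$. So there are $d^2$ matrices $\pi(\sigma_\gamma)$ which form a basis of $\Mat_d(\CC)$ for large $s$. They remain a basis outside the zero set of a nonzero holomorphic function on $\Omega$.
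\end{proof}

\section{The trace map of $H_\tau$}

The aim of this section is the following theorem, on which the rest of the paper depends.

\begin{thm}\label{trace}
For every $\tau$ and every $h\in H_\tau$ there is a unique element $\Tr(h)\in H_\tau$ such that $\pi(\Tr(h))$ is the scalar matrix $\tr\pi(h)$.
\end{thm}

The proof is in subsection \ref{pftrace}.

\subsection{Extension in codimension $2$}
Put $n=d^2$ and consider the Capelli polynomial
$$c(X_1,\dots,X_n;Y)=\sum_{\varsigma\in S_n}{\rm sgn}(\varsigma)\,Y_0X_{\varsigma(1)}Y_1\cdots X_{\varsigma(n)}Y_n .$$
It does not vanish identically on $\Mat_d(\CC)$. For $d\times d$ matrices over a commutative ring it satisfies Razmyslov's identity (see \cite{R}, \cite[Section 1.4]{Ro}):
\begin{equation}\label{razm}
d\,\tr(h)\,c(X_1,\dots,X_n;Y)=\sum_{i=1}^n c(X_1,\dots,hX_i,\dots,X_n;Y).
\end{equation}
Indeed, $c$ is an alternating form of top degree in the $X_i$, and left multiplication by $h$ on $\Mat_d$ has trace $d\tr(h)$.

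By a \emph{Capelli value} we mean a value of $c$ on elements of $\Br$. In any quotient of the group algebra of $\Br$ the Capelli values span a two-sided ideal. Let $J$ be this ideal in $H_0=\CC[\Gamma]$, and write $\pi_0$ for $\pi$ at $\tau=0$.

\begin{lem}\label{codim}
If $\varepsilon\in\Mat_d(\OO(\Omega))$ and $\varepsilon\,\pi_0(J)\subset\pi_0(H_0)$, then $\varepsilon\in\pi_0(H_0)$.
\end{lem}

\begin{proof}
Let $\mathbb T=\Spec\CC[\Lambda]$. The algebra $H_0$ is a finite module over its central subalgebra $\CC[\Lambda]^W$, and its fiber at a free $W$-orbit in $\mathbb T$ is $\Mat_d(\CC)$. The ideal $J$ maps onto such a fiber, so the support of $H_0/J$ contains no free orbit. The annihilator of $H_0/J$ is $I=J\cap\CC[\Lambda]^W$. Hence all common zeros of $I$ in $\mathbb T$ have nontrivial stabilizers.

For $w\ne1$, the codimension of the fixed locus of $w$ in $\mathbb T$ is the rank of $w-1$ on $\Lambda$. This is twice its complex rank on $V$, so it is at least $2$. Thus $I\ne0$, and the elements of $I$ have no common prime divisor in the factorial ring $\CC[\Lambda]$.

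For $f\in I$ write $\varepsilon\pi_0(f)=\pi_0(h_f)$, and fix a nonzero $f_1\in I$. Since $\pi_0$ is injective, $fh_{f_1}=f_1h_f$ for all $f\in I$. Expand this equality in the basis $W$ of $H_0$ over $\CC[\Lambda]$. We see that $f_1$ divides every coefficient of $h_{f_1}$, say $h_{f_1}=f_1h$. As $\pi_0(f_1)$ is a nonzero scalar function, $\varepsilon=\pi_0(h)$.
\end{proof}

\subsection{Proof of Theorem \ref{trace}}\label{pftrace}
Uniqueness follows from Corollary \ref{faithful}. For existence we may assume that $h\in\Br$, represented by a polygonal path. We now let $\tau$ vary.

\emph{Step 1: the trace exists to every order in $\tau$.}
Let $\mm$ be the maximal ideal of $\CC[[\tau]]$, let $R_k=\CC[[\tau]]/\mm^k$, and let $H^{(k)}$ be the Hecke algebra over $R_k$. Taylor expansion gives a homomorphism
$$\pi:H^{(k)}\to R_k\otimes\Mat_d(\OO(\Omega)).$$
Suppose that a finite sum $\sum a_\gamma\pi(\sigma_\gamma)$ with $a_\gamma\in R_k$ vanishes modulo $\mm^j$. Then all $a_\gamma$ lie in $\mm^jR_k$, as one sees by taking the terms of lowest order and applying Corollary \ref{faithful}(1) at $\tau=0$. Together with Proposition \ref{span} over $R_k$, this shows that for $g\in H^{(k)}$
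\begin{equation}\label{strict}
\pi(g)\equiv0\pmod{\mm^j}\quad\Longrightarrow\quad g\in\mm^jH^{(k)} .
\end{equation}

We claim that $\tr\pi(h)$ modulo $\mm^k$ belongs to $\pi(H^{(k)})$. For $k=0$ there is nothing to prove. Assume the claim for $k$, and choose $g\in H^{(k+1)}$ such that
$$\varepsilon=\tr\pi(h)-\pi(g)\in(\mm^k/\mm^{k+1})\otimes\Mat_d(\OO(\Omega)).$$
For any Capelli value $c$, identity (\ref{razm}) gives $\varepsilon\pi(c)\in\pi(H^{(k+1)})$. This matrix equals $\varepsilon\pi_0(c)$ and vanishes modulo $\mm^k$. By (\ref{strict}) it lies in $(\mm^k/\mm^{k+1})\otimes\pi_0(H_0)$. So Lemma \ref{codim} applies to each component of $\varepsilon$ in a basis of $\mm^k/\mm^{k+1}$. It gives $\varepsilon\in\pi(\mm^kH^{(k+1)})$, which proves the claim for $k+1$.

Put $\Phi=\tr\pi(h)\cdot\pi(\sigma_1)$. We have obtained, for every $k$, a finite expansion
\begin{equation}\label{expand}
\Phi\equiv\sum_{\gamma\in S_k}a_\gamma\pi(\sigma_\gamma)\pmod{\mm^k},\qquad 0\ne a_\gamma\in R_k .
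\end{equation}

\emph{Step 2: the sets $S_k$ are bounded.}
Let $L$ be the sum of the lengths of $h$ and $\sigma_1$. Fix a generic $\theta$ and a regular $\beta$, and restrict (\ref{expand}) to the ray $(s\theta,\beta)$. The assertions of Lemma \ref{wkb} are locally uniform in $\tau$, so by Cauchy's formula they pass to Taylor coefficients in $\tau$. Thus the left side is $O(e^{s\|\theta\|L})$.

Let $\gamma\in S_k$ be the element with the largest $N_\theta(v_\gamma)$. By (\ref{lead}), the right side multiplied by $e^{-s\theta(v_\gamma^\theta)}$ tends to
$$a_\gamma\otimes E_\theta(v_\gamma)\rho_\beta(\gamma)\ne0 .$$
Therefore $N_\theta(v_\gamma)\le\|\theta\|L$. It follows that $\re\theta(v_{\gamma'})\le\|\theta\|L$ for all $\gamma'\in S_k$ and all generic $\theta$. Since generic forms are dense, $S_k$ is contained in the finite set
$$S=\{\gamma\in\Gamma:\ |v_\gamma|\le L\},$$
which does not depend on $k$.

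\emph{Step 3: continuation in $\tau$.}
Choose any $|S|+1$ linear functionals on $\Mat_d(\OO(\Omega))$, each of which evaluates one matrix entry at one point. Apply them to $\Phi$ and to $\pi(\sigma_\gamma)$, $\gamma\in S$, and take the determinant of the resulting square matrix. This is an entire function of $\tau$. By (\ref{expand}) it vanishes modulo $\mm^k$ for every $k$, so it is zero.

Hence for each fixed $\tau$ the functions $\Phi$ and $\pi(\sigma_\gamma)$, $\gamma\in S$, are linearly dependent. By Corollary \ref{faithful}(1), $\Phi$ is a linear combination of the $\pi(\sigma_\gamma)$. That is, $\Phi=\pi(\sigma_1g)$ for some $g\in H_\tau$, and $\pi(g)=\tr\pi(h)$. \qed

\section{The spectrum of the center of $H_\tau$}

Let $Z_\tau$ be the center of $H_\tau$ and $M_\tau=\Spec Z_\tau$. Choose a representative $\lambda$ of each $W$-orbit in $\Lambda$, and a point $z$ such that $[z-\lambda,z]\subset V^\circ$. This segment is a closed path in $X^\circ$, so it defines a conjugacy class in $\Br$. We denote by $t_\lambda\in Z_\tau$ the value of $\Tr$ on this class, and set $t_{w\lambda}=t_\lambda$. For $\tau=0$ these elements are nonzero multiples of the orbit sums in $\CC[\Lambda]^W$.

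\begin{thm}\label{center}
The following hold for every classical $\tau$.
\begin{enumerate}
\item $Z_\tau$ is a finitely generated domain. The algebra $H_\tau$ is prime and is a finite $Z_\tau$-module.
\item $\dim M_\tau=2r$.
\item $M_\tau$ is normal, and the elements $t_\lambda$, $\lambda\in\Lambda/W$, form a basis of $Z_\tau$.
\item The structure constants of this basis are polynomials in the $b_{F,j}$. Thus the $M_\tau$ are the fibers of a flat family over $\Spec\CC[b]$, with fiber $\Hom(\Lambda,\CC^*)/W$ at $b=0$.
\end{enumerate}
\end{thm}

\subsection{Finiteness and dimension}\label{findim}
We identify $H_\tau$ with its image under $\pi$. By Corollary \ref{faithful}(2), $Z_\tau$ consists of the scalar matrices in $H_\tau$. So $Z_\tau\subset\OO(\Omega)$ is a domain, and $Z_\tau=\Tr(H_\tau)$. If $hH_\tau h'=0$, then by the same corollary one of $h,h'$ vanishes at each point of a dense subset of $\Omega$. Since $\Omega$ is connected, one of them is zero. Thus $H_\tau$ is prime.

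We use the following theorem of Procesi \cite{P}. For finitely many generic $d\times d$ matrices, the $\CC$-algebra generated by the traces of all their monomials is finitely generated, and the algebra generated by these traces and the matrices is a finite module over it. Substitute generators of $H_\tau$ for the generic matrices. By Theorem \ref{trace}, the images of these two algebras are $Z_\tau$ and $H_\tau$. This proves (1).

A product of at most $k$ generators of $H_\tau$ is a path of length $O(k)$. By Proposition \ref{span} such products span a space of dimension $O(k^{2r})$. Hence $\dim M_\tau\le2r$.

The inclusion $Z_\tau\subset\OO(\Omega)$ defines a holomorphic map
$$\mu:\Omega\to M_\tau$$
with Zariski dense image. Since $t_\lambda=\tr\bigl(\Psi([z-\lambda,z])\rho_\beta(-\lambda)\bigr)$, Lemma \ref{wkb} gives
\begin{equation}\label{tlead}
e^{-s\theta(\lambda^\theta)}\,t_\lambda(\eta+s\theta,\beta)\longrightarrow|W_\lambda|\,e^{(\eta+\beta)(\lambda^\theta)}
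\end{equation}
locally uniformly on $\Omega$, where $W_\lambda$ is the stabilizer of $\lambda$. Choose $\lambda_1,\dots,\lambda_{2r}\in\Lambda$ in the cone (\ref{cone}), linearly independent over $\mathbb R$. The functions $(\eta+\beta)(\lambda_i)$ are linear coordinates on $V^*\times\overline V^*$, so the corresponding limits in (\ref{tlead}) have nonzero Jacobian. Therefore the Jacobian of $t_{\lambda_1},\dots,t_{\lambda_{2r}}$ is not identically zero. This proves (2). It also shows that $\mu$ has rank $2r$ on a dense open subset of $\Omega$.

\subsection{Normality and the basis}
Fix a regular $\beta$. Let $\theta$ be generic and $0\ne f\in Z_\tau$. Write $\sigma_1f=\sum a_\gamma\sigma_\gamma$, so that
$$f\,\pi(\sigma_1)=\sum a_\gamma\pi(\sigma_\gamma).$$
Among the $\gamma$ with $a_\gamma\ne0$ take the one with the largest $N_\theta(v_\gamma)$, and put $\ell_\theta(f)=v_\gamma^\theta-v_1^\theta$. Apply (\ref{lead}) to both sides. We find that
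\begin{equation}\label{flead}
e^{-s\theta(\ell_\theta(f))}f(s\theta,\beta)\ \text{ has a finite nonzero limit,}
\end{equation}
and that $E_\theta(v_\gamma)\rho_\beta(\gamma)$ is proportional to $E_\theta(v_1)$. The second fact means that $E_\theta(v_\gamma)=E_\theta(v_1)$ and that $\gamma$ is a translation. Hence $\ell_\theta(f)=w^{-1}(v_\gamma-v_1)$ for some $w\in W$, and this vector lies in $\Lambda$.

Since $\re\theta$ is injective on $\Lambda$, property (\ref{flead}) determines $\ell_\theta(f)$. So $\ell_\theta$ extends to a homomorphism from the multiplicative group of the fraction field of $Z_\tau$ to $\Lambda$, and (\ref{flead}) remains true. Put $n_\theta(f)=\re\theta(\ell_\theta(f))$. This is the exponential rate of growth of $f$ along the ray.

For $0\ne f\in Z_\tau$, the vector $\ell_\theta(f)+v_1^\theta$ lies in $Wv_\gamma$ for some $\gamma$ with $a_\gamma\ne0$. Therefore, for any generic $\theta'$,
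\begin{equation}\label{convex}
N_{\theta'}\bigl(\ell_\theta(f)+v_1^\theta\bigr)\le\max_{a_\gamma\ne0}N_{\theta'}(v_\gamma)=n_{\theta'}(f)+N_{\theta'}(v_1).
\end{equation}

Now let $f\ne0$ be an element of the fraction field which is integral over $Z_\tau$. We will show that $f$ is a linear combination of the $t_\lambda$. There is a nonzero $g\in Z_\tau$ with $gf^k\in Z_\tau$ for all $k\ge0$. Apply (\ref{convex}) to $gf^k$, divide by $k$, and let $k\to\infty$. For $\lambda=\ell_\theta(f)$ we obtain
\begin{equation}\label{bound}
N_{\theta'}(\lambda)\le n_{\theta'}(f)\quad\text{for all generic }\theta'.
\end{equation}
Taking $\theta'=\theta$ gives $\lambda^\theta=\lambda$. By (\ref{tlead}) we have $\ell_\theta(t_\lambda)=\lambda$ and $n_{\theta'}(t_\lambda)=N_{\theta'}(\lambda)$. Choose $a\in\CC$ so that the limits (\ref{flead}) for $f$ and $at_\lambda$ agree. The element $f_1=f-at_\lambda$ is again integral over $Z_\tau$. If it is nonzero, then
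$$n_\theta(f_1)<n_\theta(f),\qquad n_{\theta'}(f_1)\le n_{\theta'}(f)\ \text{ for all generic }\theta'.$$

Repeat this step, keeping $\theta$ fixed. The lattice vectors $\lambda$ which occur are distinct, because $\re\theta(\lambda)$ strictly decreases. All of them satisfy (\ref{bound}) for the original $f$, and these inequalities define a bounded subset of $V$. So the process stops, and $f$ is a linear combination of the $t_\lambda$. This shows both that $Z_\tau$ is integrally closed and that the $t_\lambda$ span it. They are linearly independent because their rates of growth $N_\theta(\lambda)$ are distinct. Part (3) is proved.

\subsection{Dependence on the parameters}
Let $h\in\Br$. By subsection \ref{pftrace} we have $\sigma_1\Tr(h)=\sum_{\gamma\in S}a_\gamma\sigma_\gamma$, with $S$ finite and independent of $\tau$. Write (\ref{razm}) for all Capelli values, multiply on the left by $\sigma_1$, and expand in the basis $\sigma_\gamma$. We get a system of linear equations for the $a_\gamma$. Its coefficients are polynomials in $b$, by Proposition \ref{span} over $\CC[b]$. For each $b$ it has exactly one solution, since the Capelli values span a nonzero ideal of the prime algebra $H_\tau$. By Cramer's rule the $a_\gamma$ are regular at every $b$, hence polynomial.

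By (\ref{bound}), a product $t_\lambda t_{\lambda'}$ involves only those $t_\nu$ with $|\nu|\le|\lambda|+|\lambda'|$. So its coefficients are also the unique solution, for each $b$, of a linear system over $\CC[b]$ in finitely many unknowns. They are therefore polynomials in $b$. This completes the proof of Theorem \ref{center}. \qed

\begin{rema}
For $r=1$ and $W=\{\pm1\}$ the algebra $H_\tau$ is the DAHA of type $C^\vee C_1$ at $q=1$, and the varieties $M_\tau$ are the cubic surfaces of \cite{O1}. This example shows that $M_\tau$ can be singular.
\end{rema}

\section{Finite dimensional representations of $H_\tau$}

Let $M^\circ\subset M_\tau$ be the set of smooth points near which $H_\tau$ is an Azumaya algebra of degree $d$. For $\chi\in M^\circ$ there is exactly one irreducible representation $E_\chi$ with central character $\chi$, and it has dimension $d$.

\begin{thm}\label{reps}
The following hold for every classical $\tau$.
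\begin{enumerate}
\item $M^\circ$ is a nonempty Zariski open subset of $M_\tau$.
\item There is a closed, nowhere dense analytic subset $\Sigma\subset M^\circ$ such that for every $\chi\in M^\circ\setminus\Sigma$ the representation $E_\chi$ is isomorphic to some $\pi_{\mathcal L,\nabla}$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of (1)]
Let $K\subset K'$ be the fraction fields of $Z_\tau\subset\OO(\Omega)$. By Corollary \ref{faithful}(2), some elements $h_1,\dots,h_{d^2}\in H_\tau$ form a basis of $\Mat_d(K')$. The coordinates $f_i$ of $h\in H_\tau$ in this basis solve the nondegenerate system
$$\sum_if_i\Tr(h_ih_j)=\Tr(hh_j),$$
so they lie in $K$. Thus $H_\tau\otimes_{Z_\tau}K'\simeq\Mat_d(K')$, and $H_\tau\otimes_{Z_\tau}K$ is central simple of degree $d$. Since $H_\tau$ is a finite $Z_\tau$-module, it is Azumaya of degree $d$ on a nonempty open set.
\end{proof}

For (2) we compactify the space of flat line bundles. The lattice $\Hom(\Lambda,2\pi{\rm i}\ZZ)\subset V^*\oplus\overline V^*$ projects isomorphically onto a cocompact lattice in $\overline V^*$. Its action by translations extends to $\PP(V^*\oplus\CC)\times\overline V^*$, and the quotient is a compact complex manifold $\overline B$. The image $B\subset\overline B$ of $\Omega$ parametrizes the pairs $(\mathcal L,\nabla)$, and $\overline B\setminus B$ is a closed analytic subset. The map $\mu$ descends to $B$. Consider its graph
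$$G=\{(\chi,\xi)\in M^\circ\times B:\ \mu(\xi)=\chi\}.$$
This is a manifold of dimension $2r$. Denote by $\pi_\xi$ the representation attached to $\xi\in B$. It has the same dimension as $E_\chi$. So $(\chi,\xi)\in G$ if and only if $\pi_\xi\simeq E_\chi$, and this holds if and only if there is a nonzero homomorphism $\pi_\xi\to E_\chi$.

\begin{lem}\label{closure}
The closure $\overline G$ of $G$ in $M^\circ\times\overline B$ is analytic.
\end{lem}

\begin{proof}
The statement is local. We work on $U\times\PP(V^*\oplus\CC)\times U'$, where $U\subset M^\circ$ and $U'\subset\overline V^*$ are small balls. The ball $U'$ may contain nonregular points. By resolution of singularities, choose a compact manifold $\widetilde X$ and a map $\widetilde X\to X$ which is an isomorphism over $X^\circ$, such that $D=\widetilde X\setminus X^\circ$ is a divisor with normal crossings.

An Azumaya algebra splits locally in the analytic topology. So the $E_\chi$, $\chi\in U$, form a holomorphic family of $W$-equivariant flat bundles on $X^\circ$. Choose a branch of the logarithm near the finitely many eigenvalues of the local monodromies around $D$ at the center of $U$. After shrinking $U$, Deligne's construction \cite[II.5]{D} with this branch extends our family to a holomorphic family of bundles $\mathcal E_\chi$ on $\widetilde X$ with logarithmic connections. The eigenvalues of their residues are bounded on $U$.

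Let $\mathcal F_\beta$ be the pullback to $\widetilde X$ of the bundle on $X$ defined by $\rho_\beta|_\Lambda$. These bundles form a holomorphic family over all of $U'$. For regular $\beta$, the system (\ref{system}) is a logarithmic connection on $\mathcal F_\beta$, by Proposition \ref{dunkl}(3). Its residue along a component $D_i$ of $D$ is
$$\rho_\beta\Bigl(\sum_F{\rm ord}_{D_i}(\alpha_F)\,c_F\Bigr).$$
The sum lies in the group algebra of the finite stabilizer of a point, and it does not depend on $(\eta,\beta)$. So the eigenvalues of these residues belong to a fixed finite set.

A horizontal map between two logarithmic connections is meromorphic along $D$. Its order along a component is a difference of eigenvalues of the two residues. Hence there is an integer $k$, independent of $\chi,\eta,\beta$, such that every homomorphism $\pi_\xi\to E_\chi$ is given by a section
$$\varphi\in H^0\bigl(\widetilde X,\ \mathcal F_\beta^*\otimes\mathcal E_\chi(kD)\bigr).$$
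By Grauert's theorem on cohomology and base change \cite[Chapter III]{BS}, these spaces of sections are, locally on $U\times U'$ and compatibly with base change, the kernels of a holomorphic matrix. Thus the triples $(\chi,\beta,[\varphi])$, where $\varphi\ne0$ is taken up to a scalar, form an analytic space $\mathcal S$ which is proper over $U\times U'$.

Equivariance of $\varphi$ on $X^\circ$ is expressed by holomorphic equations on $\mathcal S$. Horizontality is expressed by equations which are affine in $\eta$, and which become holomorphic in $\beta$ after multiplication by the function from Proposition \ref{dunkl}(1). Homogenize them in $\eta$. Together these equations define a closed analytic subset of $\mathcal S\times\PP(V^*\oplus\CC)$. By Remmert's proper mapping theorem, its image $G'$ in $U\times\PP(V^*\oplus\CC)\times U'$ is analytic. Over $B$ the set $G'$ coincides with $G$. Therefore $\overline G$ is locally the union of those irreducible components of $G'$ which do not lie over $\overline B\setminus B$.
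\end{proof}

\begin{proof}[Proof of Theorem \ref{reps}(2)]
The manifold $M^\circ$ is connected, since $M_\tau$ is irreducible. The projection $\overline G\to M^\circ$ is proper, so by Lemma \ref{closure} its image is a closed analytic subset. By subsection \ref{findim}, $\mu$ has rank $2r$ at some point of the nonempty open set $\mu^{-1}(M^\circ)$. So this image has an interior point, and it is all of $M^\circ$.

The analytic set $\overline G$ has pure dimension $2r$. Its part $\overline G\setminus G$ over $\overline B\setminus B$ is a nowhere dense closed analytic subset, so it has dimension less than $2r$. Let $\Sigma$ be the image of $\overline G\setminus G$ in $M^\circ$. It is a closed analytic subset of dimension less than $2r$, and every point of $M^\circ\setminus\Sigma$ is the image of a point of $G$.
\end{proof}

\begin{rema}
Suppose that $e\in H_\tau$ is an idempotent with $\Tr(e)=1$. Then $\pi(e)$ has rank $1$, so $ehe=\Tr(ehe)e$ for all $h\in H_\tau$. Also $\Tr(fe)=f$ for $f\in Z_\tau$. Thus the Satake map $Z_\tau\to eH_\tau e$, $f\mapsto fe$, is an isomorphism with inverse $\Tr$.
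\end{rema}

\section{Appendix}

\subsection{Moving a segment across a mirror}
We use only the relations (\ref{hecke}), so the ring of coefficients is arbitrary.

\begin{lem}\label{cross}
Let $a\in\Gamma x$ and $z_*\in V^\circ$, and suppose that $[a,z_*]$ meets exactly one mirror $F$. Let $z_-,z_+$ be visible points sufficiently close to $z_*$. Then in $P(z_+)$ the path $[a,z_-]\cup[z_-,z_+]$ equals $[a,z_+]$ plus a linear combination of polygonal paths of length less than $|a-z_+|$.
\end{lem}

\begin{proof}
Let $o$ be the point where $[a,z_*]$ meets $F$, and put $n=n_F$. For $0\le j\le n$ define a path $p_j$ as follows. It runs along $[s_F^{-j}a,o]$ until it is near $o$, turns around $F$ through the angle $-\pi+2\pi j/n$, continues along $[o,z_*]$, and ends with $[z_*,z_+]$. The path $p_{j+1}$ is obtained from $p_j$ by a fixed braid reflection around $F$. So (\ref{hecke}) gives
$$p_n=p_0+\sum_{0<j<n}b_{F,j}\,p_j .$$
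Each of the two paths in the lemma is homotopic to $p_0$ or to $p_n$, according to the side on which it passes $F$. It remains to shorten $p_j$ for $0<j<n$.

For such $j$ we have $s_F^{-j}a\ne a$ and $|s_F^{-j}a-o|=|a-o|$. Thus the broken line $[s_F^{-j}a,o]\cup[o,z_*]$ has length $|a-z_*|$ and has a true corner at $o$. Cut off this corner by a short chord. The chord misses $F$ and turns around it through the same angle as $p_j$, because that angle is less than $\pi$ in absolute value. So $p_j$ is homotopic to a polygonal path of length at most $|a-z_*|-\epsilon+|z_*-z_+|$, where $\epsilon>0$ does not depend on $z_\pm$. This is less than $|a-z_+|$ when $|z_*-z_+|<\epsilon/2$.
\end{proof}

\subsection{Proof of Proposition \ref{span}}
We use induction on the cardinality of the finite set
$$\mathcal A(z,L)=\{a\in\Gamma x:\ |a-z|<L\},$$
for all visible $z$ and all $L$ at once. If this set is empty, there are no paths to consider.

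For $a\in\Gamma x$ and a mirror $F$, the \emph{shadow} of $F$ from $a$ is the set of points $z'$ such that $[a,z']$ meets $F$. It is a closed half of the real hyperplane through $a$ and $F$. A point is visible exactly when it lies in no shadow. By (G1), the shadows of two distinct mirrors from the same $a$ meet in real codimension at least $2$.

Take a polygonal path of length less than $L$ from $\Gamma x$ to $z$. We may assume that it has more than one edge. Let $q$ be the part after its first edge. Move the interior vertices slightly, keeping the homotopy class and the bound on the length. We can arrange that all vertices of $q$ are visible, that $q$ meets each shadow in a finite set, and that it never meets two shadows from the same $a$ at one point. Visible points are then dense in $q$. Only finitely many points of $q$ lie in shadows from points of $\mathcal A(z,L)$, since the family of mirrors is locally finite. Call them crossings.

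For $z'$ on $q$, let $l(z')$ be the length of the remaining part of $q$, from $z'$ to $z$. We claim that for visible $z'$ the part of the path up to $z'$ is a linear combination of segments $[a,z']$ with
\begin{equation}\label{invariant}
|a-z'|+l(z')<L .
\end{equation}
This is true at the first point of $q$. By the triangle inequality, (\ref{invariant}) implies $a\in\mathcal A(z,L)$, and it persists as $z'$ moves forward. Between crossings the segments $[a,z']$ move by a homotopy in $V^\circ$, so the claim is preserved there.

At a crossing $z_*$, choose visible points $z_-,z_+$ of $q$ just before and just after it. Let $a$ satisfy (\ref{invariant}) at $z_-$, and hence at $z_+$. If $[a,z_*]$ meets no mirror, nothing changes. Otherwise Lemma \ref{cross} replaces the prolonged segment by $[a,z_+]$ and paths of length less than $L'=|a-z_+|$. By (\ref{invariant}),
$$\mathcal A(z_+,L')\subset\mathcal A(z,L)\setminus\{a\}.$$
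The induction hypothesis therefore expresses these shorter paths through segments $[a',z_+]$ with $|a'-z_+|<L'$. Such $a'$ satisfy (\ref{invariant}) at $z_+$. So the claim holds along all of $q$, and at $z'=z$ it is the statement of the proposition. \qed

\end{document}
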